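\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{TheoA}{Theorem A}
\newtheorem*{TheoB}{Theorem B}
\newtheorem*{TheoC}{Theorem C}
\newtheorem*{TheoD}{Theorem D}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{L}(\mathrm{G})}
\newcommand{\Gh}{\widehat{\mathbb{G}}}
\newcommand{\ten}{\otimes}
\newcommand{\dem}{\noindent {\bf Proof. }}
\newcommand{\demof}[1]{\noindent {\bf Proof of #1. }}
\newcommand{\fin}{\hspace*{\fill} $\square$ \vskip0.2cm}

\begin{document}

\title[Littlewood-Paley theory for hyperbolic groups]{Littlewood-Paley theory \\ for hyperbolic group von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

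\begin{abstract}
We prove Littlewood-Paley inequalities for the word length in the noncommutative $L_p$ spaces of every hyperbolic group. Functions of the word length are $L_p$ multipliers under a H\"ormander condition of order $s > 3|\frac12-\frac1p|$, and this index is optimal for every $p$ and every nonelementary hyperbolic group. The results are new already for free groups. The proof expands square functions and, for a commutator estimate, applies the crossed product transference of Junge, Mei and Parcet to the Busemann cocycle. The same method gives the optimal angle in the holomorphic functional calculus for Markov semigroups of Fourier multipliers. We also solve Ozawa's compactness problem for all hyperbolic groups.
\end{abstract}

\maketitle

\addtolength{\parskip}{+1ex}

\section*{{\bf Introduction and main results}}

Dyadic decompositions of the frequency space underlie most $L_p$ estimates in Euclidean harmonic analysis. Every finitely generated group has dyadic annuli too, defined by its word length. Does the resulting smooth decomposition of a Fourier series converge unconditionally in $L_p$? How many derivatives, measured at each dyadic scale, make a function of the word length an $L_p$ multiplier? As far as we know, both questions have remained open for every $p \neq 2$ on the free group with two generators. In this paper we answer them for all Gromov hyperbolic groups.

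Let $\G$ be a countable discrete group and let $\V$ be the von Neumann algebra generated by its left regular representation $\lambda$. An element $f = \sum_g \widehat f(g)\lambda(g)$ has trace $\tau_\G(f) = \widehat f(e)$, and $L_p(\Gh)$ is the completion of $\V$ for the norm $\tau_\G(|f|^p)^{1/p}$. A bounded symbol $m: \G \to \C$ defines the Fourier multiplier $T_m: \lambda(g) \mapsto m(g)\lambda(g)$. It is completely bounded (cb) on $L_p(\Gh)$ when it is bounded uniformly over Fourier series with matrix coefficients. We write $|g|$ for the word length relative to any fixed finite symmetric generating set, and we call a symbol radial if it only depends on $|g|$.

Radial cb multipliers on $\V$ itself are well understood, see \cite{H,HSS} for free groups and \cite{MS,O1} for hyperbolic groups. These results control one dyadic scale at a time. They do not reach singular symbols like $|g|^{it}$, which are unbounded at $p=\infty$ even for $\G = \Z$. Junge, Le Merdy and Xu \cite{JLX} proved that a function of the word length of a free group is an $L_p$ multiplier if it is bounded and holomorphic in a sector of half-angle greater than $\pi|\frac12-\frac1p|$. This excludes compactly supported cutoffs. Junge, Mei and Parcet \cite{JMP} obtained H\"ormander-Mihlin and Littlewood-Paley theorems under finite smoothness, with the norm of a finite-dimensional cocycle in place of $|g|$. However, the word length of a free group comes from an infinite-dimensional cocycle, and a hyperbolic group with property (T) has no unbounded Hilbert space cocycle. The Mihlin theory of Mei, Ricard and Xu \cite{MRX} on free groups concerns symbols depending on the first few syllables of a word.

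More recently, Gonz\'alez-P\'erez, Parcet, P\'erez Garc\'ia and Wang \cite{GPPW} proved a radial Schur multiplier theorem on the Schatten classes over trees. See also \cite{Ar2}, and \cite{GLP} for mixed-norm spaces. But it is also shown in \cite{GPPW} that Schatten class estimates do not transfer to $L_p(\Gh)$ for free groups, so the Fourier problem requires a different approach.

Fix an even smooth function $\varphi$ with $1_{[-1,1]} \le \varphi \le 1_{[-2,2]}$, put $\eta(x) = \varphi(x) - \varphi(2x)$ and let $\Delta_j$ be the multiplier with symbol $\eta(2^{-j}|g|)$. As usual, $L_p(\Gh;\ell^2_{rc})$ is the intersection of the row and column square function spaces for $p \ge 2$ and their sum for $p \le 2$.

\begin{TheoA}
Let $\G$ be a hyperbolic group and $1<p<\infty$. The multipliers $\sum_{j \ge 0} \varepsilon_j \Delta_j$ are cb on $L_p(\Gh)$, uniformly in $\varepsilon_j = \pm 1$. Moreover
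$$\|f\|_p \, \sim \, |\widehat f(e)| + \big\| (\Delta_j f)_{j \ge 0} \big\|_{L_p(\Gh;\ell_{rc}^2)},$$
and the same holds with matrix coefficients.
\end{TheoA}

Smooth cutoffs are needed here, since the projections onto the balls of a free group are not uniformly bounded for $p>3$ \cite{BF}. Our second result finds the exact order of smoothness. Let $W^{s,q}$ be the Bessel potential space on $\R$. Given $m: \R_+ \to \C$, continuous away from $0$, set
$$\|m\|_{s,q} \, = \, \sup_{t>0} \big\| \eta \, m(t|\cdot|) \big\|_{W^{s,q}}.$$

\begin{TheoB}
Let $\G$ be a hyperbolic group, $1 < p \neq 2 < \infty$ and $\frac1q = |\frac12 - \frac1p|$.
\begin{itemize}
\item[i)] If $s > 3/q$, then
$$\big\| T_{m(|\cdot|)}: L_p(\Gh) \to L_p(\Gh) \big\|_{cb} \, \lesssim \, |m(0)| + \|m\|_{s,q}.$$
\item[ii)] If $s < 3/q$ and $\G$ is not virtually cyclic, there exists $m$ with $\|m\|_{s,q} < \infty$ such that $T_{m(|\cdot|)}$ is not bounded on $L_p(\Gh)$.
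\end{itemize}
\end{TheoB}

By Sobolev embedding, the condition $\|m\|_{s,2} < \infty$ for some $s > \frac32$ suffices for all $1<p<\infty$, and $\frac32$ cannot be lowered. Thus every nonelementary hyperbolic group has the H\"ormander index of $\R^3$, whatever its growth rate or its boundary. In particular, the word length has a bounded $H_\infty$-calculus on every sector.

Both theorems come from a principle which is not tied to hyperbolic geometry: uniform estimates at single scales can be added up, with an arbitrarily small loss in $p$. It also applies to Hilbert space cocycles of any dimension. Carbonaro and Dragi\v{c}evi\'c \cite{CD} proved that generators of symmetric contraction semigroups on classical $L_p$ spaces have an $H_\infty$-calculus with the optimal angle
$$\theta_p \, = \, \arcsin |1 - 2/p|.$$
Their Bellman function argument is commutative. For Markov semigroups on $\V$, the best general angle we know of is $\pi|\frac12-\frac1p| > \theta_p$, see \cite{Ar1,JLX}.

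\begin{TheoC}
Let $\G$ be any countable discrete group and let $\psi: \G \to \R_+$ be symmetric and conditionally negative, with $\psi(e)=0$. Let $1<p<\infty$ and $\theta_p < \theta < \pi$. If $m$ is bounded and holomorphic on $\{|\arg z| < \theta\}$, and we set $m(0)=0$, then
$$\big\| T_{m \circ \psi}: L_p(\Gh) \to L_p(\Gh) \big\|_{cb} \, \lesssim \, \|m\|_\infty.$$
No angle smaller than $\theta_p$ works for all $(\G,\psi)$.
\end{TheoC}

Our last result deals with the angular variable. Ozawa \cite{O2} asked whether, for a free group, the commutators below map the unit ball of $\V$ into a compact subset of $L_2(\Gh)$. He pointed out that $L_p$ bounds for boundary multipliers would imply it. Mei and Ricard \cite{MR} solved the problem with a Cotlar identity, which was later extended to tree-like structures \cite{GPX} and to graph products \cite{LX}. A hyperbolic group may have connected boundary and no splitting, but an approximate identity turns out to be enough.

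\begin{TheoD}
Let $\G$ be a hyperbolic group. Assume that $m: \G \to \C$ satisfies $|m(ga) - m(g)| \lesssim (1+|g|)^{-\gamma}$ for all generators $a$ and some $\gamma>4$. Then $T_m$ is bounded on $L_p(\Gh)$ for $1<p<\infty$. Moreover, if $m$ is any continuous function on $\G \cup \partial \G$ and $x \in \V$, the map $f \mapsto T_m(fx) - T_m(f)x$ is compact from $\V$ to $L_2(\Gh)$.
\end{TheoD}

A commutator estimate for Theorems A, B and C uses a construction from \cite{JMP}. There a cocycle is exponentiated to a $*$-homomorphism from $\V$ into a crossed product, and an intertwining identity turns an estimate on the group into a Euclidean one. We apply this construction to the Busemann cocycle $b(g) = |\cdot| - |g^{-1} \cdot|$, which takes values in $\ell_\infty(\G)$ and has norm exactly $|g|$. It gives
$$\pi_t: \lambda(g) \mapsto e^{itb(g)}\lambda(g) \quad \mbox{and} \quad T_{e^{it|\cdot|}}(hf) = \pi_t(h) \, T_{e^{it|\cdot|}}f.$$
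For nonamenable $\G$ this crossed product has no finite trace, and we only transfer operator norms. That suffices to transfer Bernstein's inequality. We deduce that a multiplier at frequency $2^j$ almost commutes on $L_2$ with multiplication by elements of frequency $2^k$, when $k$ is much smaller than $j$. Bilinear interpolation spreads this gain to other exponents. The scales are then added by expanding square functions, with no use of the BMO spaces and singular integrals of \cite{JMP}. In particular, no Markov semigroup is needed for Theorems A and B.

Section 1 contains the commutator estimates and Section 2 the square function inequalities. Radial multipliers are studied in Section 3 and boundary multipliers in Section 4. We refer to \cite{PX2} for interpolation of noncommutative $L_p$ spaces, the noncommutative Khintchine inequality and the boundedness of triangular truncations for $1<p<\infty$. Our reference for hyperbolic groups is \cite{GH}.

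\section{{\bf Cocycles and commutators}}

We begin by isolating two properties of a length function. We check them with the Busemann cocycle for hyperbolic groups, and with a Gaussian crossed product for Hilbert space cocycles. Then we derive commutator estimates in $L_p$.

\subsection{Regular lengths}

By a \emph{length} we mean a symmetric subadditive function $\ell: \G \to \R_+$ with $\ell(e)=0$. Unlike in \cite{JMP}, conditional negativity is not assumed. We work in $\M = M_n \ten \V$ with the trace $\tau = \mathrm{tr} \ten \tau_\G$, and all constants are independent of $n$. Given a bounded function $u$, we write $u(\ell)$ for $id \ten T_{u \circ \ell}$. The supremum over $n$ of its norm on $L_p(\M)$ is the cb-norm, denoted by $\|u(\ell)\|_{(p)}$. The symmetry of $\ell$ gives $(u(\ell)f)^* = \overline u(\ell)f^*$. Therefore
\begin{equation} \label{dual}
\|u(\ell)\|_{(p)} = \|\overline u(\ell)\|_{(p)} = \|u(\ell)\|_{(p')} \le \|u(\ell)\|_{(r)} \quad \mbox{for} \quad r' \le p \le r.
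\end{equation}
For a multiplier $T$, $h \in \M$ and $k \in \Z$ we set
$$[T,h]f = T(hf) - h \, Tf \quad \mbox{and} \quad Q_k = \exp(-4^{-k}\ell^2).$$
We call $\ell$ \emph{regular} when the following estimates hold uniformly in $k \in \Z$ and $t \in \R$
\begin{itemize}
\item[(R1)] $\|Q_k\|_{(\infty)} \lesssim 1$,
\item[(R2)] $\big\| [\cos(t\ell), Q_kh]f \big\|_2 \lesssim 2^k |t| \, \|h\|_\infty \|f\|_2$.
\end{itemize}

\subsection{The Busemann cocycle}

We say that $\ell$ has \emph{order} $\alpha \ge 0$ if
$$\|e^{-z\ell}\|_{(\infty)} \, \lesssim \, \big( |z|/\mathrm{Re}\, z \big)^\alpha \quad \mbox{for} \quad \mathrm{Re}\, z > 0.$$
Ozawa proved in \cite[Theorem 1]{O1} that for a hyperbolic group and $|w|<1$, the symbol $w^{|g|}$ has cb-norm at most $C|1-w|/(1-|w|)$ on $\V$. Since $|1-e^{-z}| \le |z| \int_0^1 e^{-t \mathrm{Re}\, z}dt$, \emph{the word length of a hyperbolic group has order $1$}. This is the only use of hyperbolicity in Theorems A and B i).

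\begin{lemma} \label{single}
Let $\ell$ have order $\alpha$ and $s > \alpha + \frac12$. If $u$ is supported in $[-4,4]$, then
$$\sup_{t>0} \|u(t\ell)\|_{(\infty)} \, \lesssim \, \|u\|_{W^{s,2}}.$$
\end{lemma}

\dem Write $u(x)e^x = \int a(\sigma)e^{i\sigma x}d\sigma$, so that $u(t\ell) = \int a(\sigma) e^{-t(1-i\sigma)\ell}d\sigma$. Its norm is dominated by $\int |a(\sigma)|(1+|\sigma|)^\alpha d\sigma$, and we apply Cauchy-Schwarz. \fin

The formula $b(g)(x) = \ell(x) - \ell(g^{-1}x)$ defines a cocycle for the translation action on $\ell_\infty(\G)$, with $\|b(g)\|_\infty = \ell(g)$. It appears in the work of Connes \cite{Co} and Rieffel \cite{Ri} on the commutators $[\ell,h]$. Representing the crossed product $\ell_\infty(\G) \rtimes \G$ on $\ell_2(\G)$, we have
$$\pi_t(\lambda(g)) \, := \, e^{itb(g)}\lambda(g) \, = \, e^{it\ell}\lambda(g)e^{-it\ell}.$$
Hence $\pi_t$ extends to a $*$-homomorphism on $\M$, and the intertwining identity reads
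\begin{equation} \label{inter}
[e^{it\ell},h] \, = \, (\pi_t(h) - h) \, e^{it\ell} \quad \mbox{on} \quad L_2(\M).
\end{equation}

\begin{lemma} \label{reg1}
Every length of finite order is regular.
\end{lemma}

\dem Assume first that $\widehat h$ is supported in $\{\ell \le \rho\}$. Let $\xi, \xi' \in \C^n \ten \ell_2(\G)$ be finitely supported unit vectors. The function $t \mapsto \langle \xi', \pi_t(h)\xi \rangle$ is bounded by $\|h\|_\infty$, and it is a finite sum of exponentials with frequencies $b(g)(x) \in [-\rho,\rho]$. Bernstein's inequality yields $\|\pi_t(h) - h\| \le \rho |t| \, \|h\|_\infty$. By \eqref{inter}, the same bound holds for $[\cos(t\ell),h]$ on $L_2(\M)$.

Now write $e^{-x^2} = \sum_{i \ge 0} u_i(2^{-i}x)$ with $u_0(x) = \varphi(x)e^{-x^2}$ and $u_i(x) = \eta(x)e^{-4^ix^2}$ for $i \ge 1$. We have $\|u_i\|_{W^{s,2}} \lesssim 4^{-i}$ for each fixed $s$. Given any $h \in \M$, Lemma \ref{single} gives $Q_kh = \sum_i h_i$ with $\|h_i\|_\infty \lesssim 4^{-i}\|h\|_\infty$ and $\widehat h_i$ supported in $\{\ell \le 2^{k+i+1}\}$. Summing in $i$ proves (R1) and (R2). \fin

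\subsection{Hilbert space cocycles}

Any $\psi$ as in Theorem C has the form $\psi(g) = \|b(g)\|^2$, where $b: \G \to \mathcal H$ is a cocycle for an orthogonal representation $\sigma$. Thus $\sqrt\psi$ is a length. The Gaussian form of the crossed product construction used below is taken from \cite{JMP2}.

\begin{lemma} \label{reg2}
The length $\ell = \sqrt\psi$ is regular.
\end{lemma}

\dem The maps $Q_k$ are unital and completely positive by Schoenberg's theorem, which gives (R1). By Kaplansky's density theorem, it suffices to prove (R2) for finitely supported $\widehat h$. Let $W: \mathcal H \to L_2(\Omega)$ be the Gaussian process and consider the $*$-homomorphism $\pi_t: \lambda(g) \mapsto e^{itW(b(g))} \rtimes \lambda(g)$ into $L_\infty(\Omega) \rtimes \G$. Restricting $\pi_t(h)$ to vectors which are constant on $\Omega$, we see that
$$\xi \, \mapsto \, \sum\nolimits_g e^{itW(b(g))} \ten \big( \widehat h(g) \ten \lambda(g) \big)\xi$$
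has norm at most $\|h\|_\infty$. The component of $e^{itW(v)}$ in the first chaos is $ite^{-t^2\|v\|^2/2}W(v)$. We project onto it and take $t^2/2 = 4^{-k}$ to obtain
\begin{equation} \label{grad}
\|\delta(Q_kh)\| \le 2^k\|h\|_\infty, \quad \mbox{where} \quad \delta(h)\xi = \sum\nolimits_g b(g) \ten \big( \widehat h(g) \ten \lambda(g) \big)\xi.
\end{equation}

Define $\partial: \ell_2(\G) \to \mathcal H_\C \ten \ell_2(\G)$ by $\partial \delta_g = b(g) \ten \delta_g$. On the direct sum of these spaces let $\Pi = \lambda \oplus (\sigma \ten \lambda)$. The cocycle law gives
$$[\mathcal D, \Pi(h)] = \begin{pmatrix} 0 & -\delta(h^*)^* \\ \delta(h) & 0 \end{pmatrix} \quad \mbox{for} \quad \mathcal D = \begin{pmatrix} 0 & \partial^* \\ \partial & 0 \end{pmatrix}.$$
Here $\mathcal D$ is a direct sum over $\G$ of bounded self-adjoint operators. Duhamel's formula on finitely supported vectors and \eqref{grad} show that $\|[e^{it\mathcal D}, \Pi(Q_kh)]\| \le 2^k|t| \, \|h\|_\infty$. Since $\partial^*\partial = \ell^2$, the upper left corner of $e^{it\mathcal D}$ is $\cos(t\ell)$, and (R2) follows. \fin

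\subsection{Commutators in $L_p$}

Let $\ell$ be regular and $2 < r \le \infty$. A sequence $T_j = u_j(2^{-j}\ell)$, $j \in \Z$, will be called \emph{$r$-admissible} if
\begin{itemize}
\item[i)] $\sup_j \|T_j\|_{(r)} < \infty$,
\item[ii)] $u_j = c_j + v_j$, where $(c_j)$ is a bounded sequence of scalars and the $v_j$ are even functions, bounded in $L_2(\R)$ and in some H\"older space $\mathcal C^\beta(\R)$ with $0<\beta<1$.
\end{itemize}
Termwise products of $r$-admissible sequences are $r$-admissible. The sequence $(Q_j)$ and the constant sequence $(id)$ are $\infty$-admissible.

\begin{lemma} \label{comm}
Let $(T_j)$ be $r$-admissible, $r' < c \le a < r$ and $\frac1b = \frac1c - \frac1a$. There exists $\epsilon > 0$ such that for all $j,k \in \Z$
$$\big\| [T_j, Q_kh]f \big\|_c \, \lesssim \, 2^{\epsilon(k-j)} \|h\|_b \|f\|_a.$$
\end{lemma}

\dem H\"older's inequality, \eqref{dual} and (R1) give the estimate with $\epsilon = 0$ for all such exponents. So we may assume $k \le j$. We may also take $c_j=0$, since scalars do not contribute to the commutator.

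Consider first $(a,b,c) = (2,\infty,2)$. Multiplying the Fourier transform of $v_j$ by $\varphi(\cdot/R)$, we obtain a function $w(x) = \int \omega(t)\cos(tx)\,dt$ with
$$\|v_j - w\|_\infty \lesssim R^{-\beta} \quad \mbox{and} \quad \int |t \, \omega(t)| \, dt \lesssim R^{3/2}.$$
By (R1) and (R2), the norm of $[T_j,Q_kh]$ on $L_2(\M)$ is $\lesssim (R^{-\beta} + R^{3/2}2^{k-j})\|h\|_\infty$. The choice $R = 2^{(j-k)/2}$ gives the desired decay.

In general, let $0<\vartheta<1$ and define
$$\Big( \frac1{a_1}, \frac1{b_1}, \frac1{c_1} \Big) \, = \, \Big( \frac12, 0, \frac12 \Big) + \frac1\vartheta \Big( \frac1a - \frac12, \frac1b, \frac1c - \frac12 \Big).$$
For $\vartheta$ close to $1$ these exponents still satisfy the hypotheses, so the estimate holds for them with $\epsilon=0$. Bilinear complex interpolation with $(2,\infty,2)$ completes the proof. \fin

\section{{\bf Square function inequalities}}

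We now add up the scales. We first prove an analogue of Stein's martingale inequality for admissible sequences, and then the Littlewood-Paley theorem. Doubling the exponent by expanding a square is an old device, and our use of it is modeled on Pisier and Xu's proof of the noncommutative Burkholder-Gundy inequalities \cite{PX1}. Sums in $j$ run over an arbitrary finite subset of $\Z$, which does not affect the constants.

\subsection{A Stein type inequality}

Let $\ell$ be regular and put $D_k = Q_k(1-Q_k)$. Let $F$ be the polynomial with $F(0)=0$, $F(1)=1$ and $F'$ proportional to $x^3(1-x)^3$. Then $F(x) - F(x^4) = x^4(1-x)^4P(x)$ for some polynomial $P$. Since $Q_{k-1} = Q_k^4$, we get the telescoping identity
\begin{equation} \label{repro}
F(Q_k) - F(Q_{k-1}) \, = \, D_k^4 P(Q_k).
\end{equation}
We shall also use the inequalities
\begin{align}
\Big\| \sum\nolimits_k D_k v_k \Big\|_a & \lesssim \Big( \sum\nolimits_k \|v_k\|_a^a \Big)^{\frac1a} && (1 \le a \le 2), \label{type} \\
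\Big( \sum\nolimits_j \|f_j\|_p^p \Big)^{\frac1p} & \le \Big\| \sum\nolimits_j e_{1j} \ten f_j \Big\|_p && (2 \le p < \infty). \label{diag}
\end{align}
The first follows by interpolation between (R1) for $a=1$ and Plancherel's theorem for $a=2$. For the second, project the matrix $(f_k^*f_j)$ onto its diagonal in $L_{p/2}$.

\begin{theorem} \label{Stein}
Let $\ell$ be regular, $(T_j)$ be $r$-admissible and $2 \le p < r$. Then
\begin{equation} \label{row}
\Big\| \sum\nolimits_j e_{1j} \ten T_jQ_jf_j \Big\|_p \, \lesssim \, \Big\| \sum\nolimits_j e_{1j} \ten f_j \Big\|_p,
\end{equation}
and the same holds for columns.
\end{theorem}

\dem The column case follows by taking adjoints and conjugating the symbols. The case $p=2$ is clear. Set $d_j = T_jQ_jf_j$, $x = \sum_j e_{1j} \ten f_j$ and $y = \sum_j e_{1j} \ten d_j$.

\noindent A. \emph{From $p/2$ to $p$.} Let $4 \le p < r$ and assume \eqref{row} at $p/2$. The matrix $y^*y = (d_k^*d_j)$ is self-adjoint, so its norm is at most three times that of its upper triangular part. This part equals
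$$\sum_{k \le j} e_{kj} \ten T_jQ_j(d_k^*f_j) \, - \, \sum_{k \le j} e_{kj} \ten [T_jQ_j, d_k^*]f_j \, = \, \mathrm{I} - \mathrm{II}.$$
The matrix $\mathrm I$ is obtained by applying $T_jQ_j$ to the $j$-th column of the upper triangular part of $y^*x$. Our assumption, used with larger matrix coefficients, gives
$$\|\mathrm I\|_{p/2} \, \lesssim \, \|y^*x\|_{p/2} \, \le \, \|y\|_p\|x\|_p.$$
For $\mathrm{II}$, note that $d_k^* = Q_k((T_kf_k)^*)$. We split $\mathrm{II}$ into diagonals $j = k+\nu$ and apply Lemma \ref{comm} to $(T_jQ_j)$ with $(a,b,c) = (p,p,p/2)$. By Cauchy-Schwarz and \eqref{diag}
$$\|\mathrm{II}\|_{p/2} \, \lesssim \, \sum_{\nu \ge 0} 2^{-\epsilon\nu} \Big( \sum\nolimits_k \|f_k\|_p^{p/2}\|f_{k+\nu}\|_p^{p/2} \Big)^{\frac2p} \, \lesssim \, \|x\|_p^2.$$
Hence $\|y\|_p^2 \lesssim \|y\|_p\|x\|_p + \|x\|_p^2$, which proves \eqref{row} at $p$.

For $T_j = id$ this gives \eqref{row} when $p$ is a power of $2$, and then for all $2 \le p < \infty$ by interpolation. For general $(T_j)$, it reduces the theorem to the range $2 < p \le 4$, $p<r$. We assume this from now on.

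\noindent B. \emph{Completion to an isometry.} Choose $\kappa > 2\sup_j (\|T_j\|_{(r)} + \|u_j\|_\infty)$ and let $T_j' = (\kappa^2 - |u_j|^2)^{1/2}(2^{-j}\ell)$. By \eqref{dual} and the binomial series, $\sup_j \|T_j'\|_{(r)} < \infty$. Thus $(T_j')$ is $r$-admissible, and $T_j^*T_j + T_j'^*T_j' = \kappa^2$ on $L_2(\M)$. Put $z_j = Q_jf_j$ and
$$E_j \, = \, (T_jz_j)(T_jz_j)^* + (T_j'z_j)(T_j'z_j)^* - \kappa^2z_jz_j^*.$$
Then $0 \le yy^* \le \kappa^2\sum_j z_jz_j^* + \sum_j E_j$. The first sum has norm $\lesssim \|x\|_p^2$ in $L_{p/2}$, by the case $T_j = id$. It remains to prove the same for $\sum_j E_j$.

\noindent C. \emph{Frequency localization of $E_j$.} We claim that for some $\epsilon>0$
\begin{equation} \label{loc}
\|Q_kE_j\|_{p/2} \lesssim 2^{\epsilon(k-j)}\|f_j\|_p^2, \qquad \|(1-Q_k)E_j\|_{p/2} \lesssim 2^{\epsilon(j-k)}\|f_j\|_p^2.
\end{equation}
Write $\langle v,v' \rangle = \tau(v^*v')$. Given $w = Q_kh$, we have
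$$\kappa^2\langle z_j, wz_j \rangle = \langle T_jz_j, T_j(wz_j) \rangle + \langle T_j'z_j, T_j'(wz_j) \rangle.$$
Therefore
$$\tau(h \, Q_kE_j) \, = \, \tau(wE_j) \, = \, - \big\langle T_jz_j, [T_j,w]z_j \big\rangle - \big\langle T_j'z_j, [T_j',w]z_j \big\rangle.$$
Lemma \ref{comm} with $(a,b,c) = (p,(p/2)',p')$ gives the first estimate by duality.

For the second, $E_j$ is a sum of three terms $\pm Q_j(v)Q_j(v^*)$ with $\|v\|_p \lesssim \|f_j\|_p$, and
$$(1-Q_k)\big( Q_j(v)Q_j(v^*) \big) \, = \, Q_j(v) \cdot (1-Q_k)Q_j(v^*) \, - \, [Q_k, Q_jv] \, Q_j(v^*).$$
The multiplier $(1-Q_k)Q_j$ has norm at most $4^{j-k}$ on $L_2$ and is uniformly bounded on $L_\infty$. Its norm on $L_p$ is thus $\lesssim 2^{4(j-k)/p}$. The commutator is handled by Lemma \ref{comm} for the sequence $(Q_k)$, with $(a,b,c) = (p,p,p/2)$. This proves \eqref{loc}.

\noindent D. \emph{Summation.} By \eqref{loc}, $F(Q_k)E_j$ tends to $0$ as $k \to -\infty$ and to $E_j$ as $k \to \infty$. Moreover $\|D_kE_j\|_{p/2} \lesssim 2^{-\epsilon|k-j|}\|f_j\|_p^2$. Using \eqref{repro}, \eqref{type} with $a = p/2$ and \eqref{diag}, we find
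\begin{align*}
\Big\| \sum\nolimits_j E_j \Big\|_{p/2} & \le \sum_{\nu \in \Z} \Big\| \sum\nolimits_j D_{j+\nu}\big( D_{j+\nu}^3P(Q_{j+\nu})E_j \big) \Big\|_{p/2} \\ & \lesssim \sum_{\nu \in \Z} 2^{-\epsilon|\nu|} \Big( \sum\nolimits_j \|f_j\|_p^p \Big)^{\frac2p} \, \lesssim \, \|x\|_p^2.
\end{align*}
This completes the proof. \fin

A sequence $(U_j)$ of functions of $\ell$ is \emph{unconditional} if, for each $1<p<\infty$, the norms $\|\sum_j \varepsilon_jU_j\|_{(p)}$ are bounded over all finite sums and all signs.

\begin{corollary} \label{sum}
Let $\ell$ be regular, $(T_j)$ be $r$-admissible and $(U_j)$ be unconditional. For $2 \le p<r$, the finite sums $\sum_j U_jT_jQ_jU_j$ are uniformly cb on $L_p(\Gh)$.
\end{corollary}

\dem Averaging over independent signs, we have
$$\sum\nolimits_j U_jT_jQ_jU_jf \, = \, \mathbb E \Big( \sum\nolimits_i \varepsilon_iU_i \Big) \Big( \sum\nolimits_j \varepsilon_jT_jQ_jU_jf \Big).$$
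Theorem \ref{Stein} and the noncommutative Khintchine inequality give
$$\mathbb E \Big\| \sum\nolimits_j \varepsilon_jT_jQ_jU_jf \Big\|_p \, \lesssim \, \mathbb E \Big\| \sum\nolimits_j \varepsilon_jU_jf \Big\|_p \, \lesssim \, \|f\|_p,$$
and the assertion follows. \fin

\subsection{Littlewood-Paley inequalities}

Let $\Delta_j = \eta(2^{-j}\ell)$ and $\widetilde\Delta_j = \sum_{|i-j| \le 2}\Delta_i$. The symbol of $\Delta_j$ is supported in $\{2^{j-1} \le \ell \le 2^{j+1}\}$, and that of $\widetilde\Delta_j$ equals $1$ on $\{2^{j-2} \le \ell \le 2^{j+2}\}$. We need the following theorem of Pisier \cite{P}. If $p$ is an even integer and $\tau(d_{j_1}^*d_{j_2} \cdots d_{j_{p-1}}^*d_{j_p}) = 0$ whenever the indices are distinct, then
\begin{equation} \label{porth}
\Big\| \sum\nolimits_j d_j \Big\|_p \, \le \, c_p \max \Big\{ \Big\| \sum\nolimits_j e_{1j} \ten d_j \Big\|_p, \Big\| \sum\nolimits_j e_{j1} \ten d_j \Big\|_p \Big\}.
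\end{equation}

\begin{theorem} \label{LP}
If $\ell$ has finite order, then $(\Delta_j)$ and $(\widetilde\Delta_j)$ are unconditional.
\end{theorem}

\dem It suffices to consider $(\Delta_j)$. Interpolation between Plancherel's theorem and Lemma \ref{single} gives
\begin{equation} \label{cotype}
\sum\nolimits_j \big( \|\Delta_jf\|_p^p + \|\widetilde\Delta_jf\|_p^p \big) \, \lesssim \, \|f\|_p^p \quad \mbox{for} \quad 2 \le p < \infty.
\end{equation}
Set $d_j = \Delta_jf$ and $y = \sum_j e_{1j} \ten d_j$. We first show by induction that $\|y\|_p \lesssim \|f\|_p$ for $p = 2,4,8,\ldots$ This is clear for $p=2$. Assume it for $p/2$.

By \eqref{cotype}, the five diagonals $|j-k| \le 2$ of $y^*y$ have norm $\lesssim \|f\|_p^2$ in $L_{p/2}$. If $j \ge k+3$, the Fourier support of $d_k^*$ lies in $\{\ell \le 2^{j-2}\}$. By subadditivity of $\ell$, the commutator $[\Delta_j,d_k^*]$ vanishes on the range of $1 - \widetilde\Delta_j$. Thus
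$$\sum_{j \ge k+3} e_{kj} \ten d_k^*d_j \, = \sum_{j \ge k+3} e_{kj} \ten \Delta_j(d_k^*f) \, - \sum_{j \ge k+3} e_{kj} \ten [\Delta_j,d_k^*]\widetilde\Delta_jf.$$
The first sum on the right is a triangular truncation of the matrix whose $j$-th column is $\Delta_j(y^*f)$. By induction, its norm in $L_{p/2}$ is $\lesssim \|y^*f\|_{p/2} \le \|y\|_p\|f\|_p$.

For the second sum, write $d_k^* = Q_k(h_k^*)$ with $h_k = u(2^{-k}\ell)\widetilde\Delta_kf$ and $u(x) = \eta(x)e^{x^2}$. Lemma \ref{single} shows that $\|h_k\|_p \lesssim \|\widetilde\Delta_kf\|_p$ and that $(\Delta_j)$ is $\infty$-admissible. By Lemmas \ref{reg1} and \ref{comm} and by \eqref{cotype}, the norm of this sum is dominated by
$$\sum_{\nu \ge 3} 2^{-\epsilon\nu} \Big( \sum\nolimits_k \|\widetilde\Delta_kf\|_p^{p/2}\|\widetilde\Delta_{k+\nu}f\|_p^{p/2} \Big)^{\frac2p} \, \lesssim \, \|f\|_p^2.$$
The entries with $k \ge j+3$ are the adjoints of those just considered. We get $\|y\|_p^2 \lesssim \|y\|_p\|f\|_p + \|f\|_p^2$, which closes the induction. The column estimate follows by taking adjoints.

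Now fix such a $p$ and an integer $K$ with $2^K > 4p$. Take $p$ distinct indices in one residue class modulo $K$ and let $j$ be the largest. The frequencies of $d_j$ have length at least $2^{j-1}$. Those of the other factors have total length at most $(p-1)2^{j-K+1} < 2^{j-1}$. Hence the trace of the product vanishes, and \eqref{porth} applies to $(\varepsilon_jd_j)$ on each residue class. We conclude that $\|\sum_j \varepsilon_j\Delta_jf\|_p \lesssim \|f\|_p$. Interpolation and \eqref{dual} give all $1<p<\infty$. \fin

\demof{Theorem A} The word length has order $1$, and $\Delta_j=0$ for $j<0$. Theorem \ref{LP} gives the first assertion. If $\widehat f$ is finitely supported, we have
$$f - \widehat f(e) \, = \, \mathbb E \Big( \sum\nolimits_i \varepsilon_i\widetilde\Delta_i \Big) \Big( \sum\nolimits_j \varepsilon_j\Delta_jf \Big).$$
Thus $\|f - \widehat f(e)\|_p \sim \mathbb E \|\sum_j \varepsilon_j\Delta_jf\|_p$, also with matrix coefficients. We conclude by the noncommutative Khintchine inequality and density. \fin

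\section{{\bf Radial multipliers}}

In this section we prove Theorems B and C. After Corollary \ref{sum}, the upper bounds only require estimates at a single scale. Note that $\{\ell=0\}$ is a subgroup, so its indicator function is a completely contractive multiplier.

\subsection{H\"ormander's condition}

The following result is a noncommutative counterpart of theorems of Carbery \cite{Ca} and Seeger \cite{Se} in $\R^n$. We set $\chi = \varphi(\cdot/2)$, which is supported in $[-4,4]$ and equals $1$ on the support of $\eta$.

\begin{theorem} \label{global}
Let $\ell$ have finite order and $2 < r \le \infty$. Assume that the functions $m_j = \eta \, m(2^j|\cdot|)$, $j \in \Z$, are bounded in some H\"older space and that
$$\sup\nolimits_j \|m_j(2^{-j}\ell)\|_{(r)} < \infty.$$
Then $m(\ell)$ is cb on $L_p(\Gh)$ for $r' < p < r$. Its norm is dominated by $|m(0)|$ plus these two bounds.
\end{theorem}

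\dem We may assume $p \ge 2$. Let $u_j(x) = m_j(x)\chi(x)e^{x^2}$ and $T_j = u_j(2^{-j}\ell)$. By Lemma \ref{single}, $(T_j)$ is $r$-admissible. Since $\widetilde\Delta_jT_jQ_j\widetilde\Delta_j = m(\ell)\Delta_j$, Corollary \ref{sum} and Theorem \ref{LP} bound the sums $\sum_{|j| \le N} m(\ell)\Delta_j$ uniformly in $N$. Their symbols converge pointwise to $1_{\{\ell>0\}} \, m \circ \ell$. \fin

\demof{Theorem B i)} We prove it for any length of order $\alpha$, with $3$ replaced by $2\alpha+1$. We may assume $p>2$. We interpolate the symbols as Calder\'on and Torchinsky do in \cite{CT}. The bilinear map $(u,f) \mapsto (\chi u)(2^{-j}\ell)f$ is bounded, uniformly in $j$, as a map
$$W^{s_0,q_0} \times L_2(\M) \to L_2(\M) \quad \mbox{and} \quad W^{s_1,2} \times L_\infty(\M) \to L_\infty(\M)$$
for $1<q_0<\infty$, $s_0 > 1/q_0$ and $s_1 > \alpha+\frac12$. This follows from Sobolev embedding and Lemma \ref{single}. Hence it is bounded from $W^{s_\vartheta,q_\vartheta} \times L_r(\M)$ to $L_r(\M)$, where
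$$\frac1r = \frac{1-\vartheta}2, \qquad s_\vartheta = (1-\vartheta)s_0 + \vartheta s_1, \qquad \frac1{q_\vartheta} = \frac{1-\vartheta}{q_0} + \frac\vartheta2.$$
Take $\vartheta$ slightly larger than $2/q$, so that $r>p$ and $q_\vartheta<q$. As $s > (2\alpha+1)/q$, we can also arrange $s_\vartheta < s$ by taking $s_0$ small and $s_1$ close to $\alpha + \frac12$. The functions $m_j$ are supported in $[-2,2]$ and bounded in $W^{s,q}$, so they are bounded in $W^{s_\vartheta,q_\vartheta}$. They are also bounded in a H\"older space, because $s>1/q$. Theorem \ref{global} applies. \fin

\subsection{Optimality}

The number $3$ comes from the spectral measure of the free group, which vanishes at its edges like the radial part of Lebesgue measure in $\R^3$. We move this obstruction to other hyperbolic groups by dilation.

\demof{Theorem B ii)} By duality we take $p<2$. Increasing $s$, we may assume $s>1/q$. If the assertion fails, the closed graph theorem gives
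\begin{equation} \label{false}
\|T_{m(|\cdot|)}f\|_p \, \le \, C \|m\|_{s,q}\|f\|_p \quad \mbox{whenever} \quad m(0)=0.
\end{equation}
We will deduce that $s \ge 3/q$.

\noindent A. \emph{Reduction to $\mathbb F_2$.} The group $\G$ contains two conjugate elements $a_1,a_2$ of infinite order whose four fixed points in $\partial\G$ are distinct. They have the same stable length $L = \lim_k |a_i^k|/k > 0$. The Gromov products
$$(g|h) \, = \, \tfrac12\big( |g|+|h|-|g^{-1}h| \big)$$
of distinct elements of $\{a_1^{\pm k}, a_2^{\pm k}\}$ are bounded in $k$. Let $\iota_k: \mathbb F_2 \to \G$ send the generators to $a_1^k$ and $a_2^k$. For $k$ large and any reduced word $w = x_1 \cdots x_n$, the four point inequality gives, by induction on $n$,
$$|\iota_k(w)| \, = \, \sum\nolimits_i |\iota_k(x_i)| + O(n),$$
uniformly in $k$. Thus $\iota_k$ is injective for $k$ large, so it preserves $L_p$ norms, and $|\iota_k(w)|/kL \to |w|$. The norm $\|m\|_{s,q}$ is dilation invariant. Apply \eqref{false} to $m(\cdot/kL)$ and to the image under $\iota_k$ of a fixed finitely supported Fourier series. Letting $k \to \infty$, we obtain \eqref{false} on $\mathbb F_2$.

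\noindent B. \emph{Radial test functions.} The radial subalgebra of $\mathcal L(\mathbb F_2)$ is $L_\infty([0,\pi],\mu)$ with $d\mu \sim \sin^2 t \, dt$. For $n \ge 1$, the element $3^{-n/2}\sum_{|g|=n}\lambda(g)$ corresponds to
$$X_n(t) \, = \, \frac{\mathrm{Im}(w(t)e^{int})}{\sin t} \quad \mbox{with} \quad w(t) = e^{it} - \tfrac13e^{-it},$$
see \cite{FP}. Fix $\zeta \in \mathcal C_c^\infty(0,\infty)$, real and equal to $1$ on $[1,2]$, and put $f_N = \sum_n \zeta(n/N)X_n$. By Poisson summation, $Z(t) = \sum_n \zeta(n/N)e^{int}$ satisfies
$$N|Z(t)| + |Z'(t)| \, \lesssim \, N^2(1+Nt)^{-4} \quad \mbox{on} \quad [0,\pi].$$
Since $\mathrm{Im}(wZ)$ vanishes at $0$ and $\pi$, we get $|f_N(t)| \lesssim N^2(1+Nt)^{-4}$. Therefore $\|f_N\|_p \lesssim N^{2-3/p}$.

Given signs $\varepsilon_n$, let $m(x) = \sum_{n=N}^{2N}\varepsilon_n\varphi(4(x-n))$. Then $\|m\|_{s,q} \lesssim N^s$ and $T_{m(|\cdot|)}f_N = \sum_{n=N}^{2N}\varepsilon_nX_n$. As $|w| \ge \frac23$, we have $\sum_{n=N}^{2N}X_n^2 \gtrsim N$ on $[\frac\pi3,\frac{2\pi}3]$ for large $N$. By Khintchine's inequality, some choice of signs gives $\|T_{m(|\cdot|)}f_N\|_p \gtrsim N^{1/2}$. Now \eqref{false} yields $N^{1/2} \lesssim N^{s+2-3/p}$, and so $s \ge \frac3p-\frac32 = 3/q$. \fin

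\subsection{Holomorphic multipliers}

Let $\psi$ be as in Theorem C. The estimate at a single scale is a theorem of Kriegler \cite{Kr}. We include a proof of the form that we use.

\begin{lemma} \label{sector}
If $2 \le r < \infty$ and $|\arg z| \le \frac\pi2-\theta_r$, then $\|e^{-z\psi}\|_{(r)} \le 1$.
\end{lemma}

\dem Let $\Sigma = \{|\arg z| \le \theta_r\} \cup \{0\}$ and $J(z) = z|z|^{r-2}$. The real derivative of $J$ at $z \neq 0$ satisfies
$$h \, \overline{J'(z)h} \, = \, |z|^{r-2}|h|^2\big( \tfrac r2 + (\tfrac r2-1)\omega \big) \quad \mbox{for some} \quad |\omega|=1.$$
This number lies in $\Sigma$. Integrating along a segment, $(z-z')\overline{(J(z)-J(z'))} \in \Sigma$ for all $z,z' \in \C$.

Let $S = e^{-t\psi}$. Consider $f = u\sum_i s_ip_i \in \M$, with $u$ unitary, $s_i \ge 0$ and finitely many projections $p_i$ adding up to $1$. Such elements are dense in $L_r(\M)$. Put $v_i = up_i$, $q_i = v_iv_i^*$ and $c_{ij} = \tau(v_i^*Sv_j) = \omega_{ij}|c_{ij}|$ with $|\omega_{ij}|=1$. Note that $c_{ji} = \overline{c_{ij}}$. Since $S$ is completely positive, the matrices
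$$\begin{pmatrix} q_i & -\omega_{ij}v_i \\ -\overline{\omega_{ij}}v_i^* & p_i \end{pmatrix} \quad \mbox{and} \quad \begin{pmatrix} Sq_j & Sv_j \\ Sv_j^* & Sp_j \end{pmatrix}$$
are positive. Taking the trace of their product, we get $2|c_{ij}| \le \tau(q_iSq_j) + \tau(p_iSp_j)$. Hence $\sum_j|c_{ij}| \le \tau(p_i)$. It follows that
\begin{align*}
\tau\big( (f|f|^{r-2})^*(1-S)f \big) \, = \ & \sum\nolimits_i s_i^r\Big( \tau(p_i) - \sum\nolimits_j|c_{ij}| \Big) \\ & + \frac12\sum\nolimits_{i,j}|c_{ij}| \, (s_i-\omega_{ij}s_j)\overline{\big( J(s_i)-J(\omega_{ij}s_j) \big)}
\end{align*}
belongs to $\Sigma$. By the Lumer-Phillips theorem, $\exp(-z(1-S)/t)$ is a contraction on $L_r(\M)$ for $|\arg z| \le \frac\pi2-\theta_r$. Let $t \to 0$. \fin

\demof{Theorem C} We may assume $p>2$ and $\theta<\frac\pi2$. Let $\ell = \sqrt\psi$, which is regular by Lemma \ref{reg2}. We use the known form of the theorem, with $\pi|\frac12-\frac1p|$ in place of $\theta_p$ \cite{Ar1,JLX}. The functions $\sum_j \varepsilon_j e^{-4^{-j}z}(1-e^{-4^{-j}z})$ are uniformly bounded on each sector of half-angle less than $\frac\pi2$. Hence $(D_j)$ is unconditional.

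Choose $r>p$ and $\theta'$ with $\theta_r<\theta'<\theta$. With $P$ as in \eqref{repro}, define
$$H(z) = e^{-z}(1-e^{-z})^2P(e^{-z}), \qquad u_j(x) = m(4^jx^2)H(x^2), \qquad T_j = u_j(2^{-j}\ell).$$
By Cauchy's estimates, the $u_j$ are uniformly bounded, uniformly Lipschitz and bounded in $L_2(\R)$. Taking Laplace transforms in Lemma \ref{sector}, we find $\|(z-\psi)^{-1}\|_{(r)} \lesssim 1/|z|$ on the rays $|\arg z| = \theta'$. Cauchy's formula along these rays gives
$$\|T_j\|_{(r)} \, \lesssim \, \|m\|_\infty \int_{|\arg z|=\theta'} |H(4^{-j}z)| \, \frac{|dz|}{|z|} \, \lesssim \, \|m\|_\infty.$$
Thus $(T_j)$ is $r$-admissible. By \eqref{repro}
$$\sum_{|j| \le N} D_jT_jQ_jD_j \, = \, m(\psi)\big( F(Q_N)-F(Q_{-N-1}) \big).$$
These symbols converge pointwise to $m \circ \psi$, and Corollary \ref{sum} gives the estimate.

The optimality is classical. Let $\G = \bigoplus_{\mathbb N}\Z_2$ and let $\psi$ count the nonzero coordinates. If the angle $\theta$ works, then $e^{-z\psi}$ is bounded for $\arg z = \frac\pi2-\theta$. Being an infinite tensor power, it must be contractive on $L_p(\{\pm1\})$. Test it on $1+w\varepsilon$, where $\varepsilon$ is the coordinate function and $w \in \C$ is small. We see that multiplication by $e^{-z}$ does not increase $(p-1)(\mathrm{Re}\,w)^2 + (\mathrm{Im}\,w)^2$. Differentiating at $z=0$ along the ray gives $\sin\theta \ge |1-2/p|$. \fin

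\section{{\bf Boundary multipliers and comments}}

We finish with the proof of Theorem D, which is independent of the previous sections, and with some remarks on the scope of our results.

\subsection{Ozawa's compactness problem}

We use the Cotlar identity of \cite{MR}, now with an error term. Lu and Xia \cite{LX} combined a Cotlar identity which is exact on long words with a Haagerup inequality. Here the error is present at all lengths, but it decays. Recall Haagerup's inequality for hyperbolic groups \cite{dlH,OR}: if $\widehat f$ is scalar-valued and supported in $\{|g|=n\}$, then $\|f\|_\infty \lesssim (1+n)\|f\|_2$. By duality
\begin{equation} \label{RD}
\big\| 1_{\{|g|=n\}}(\xi * \xi') \big\|_{\ell_2(\G)} \, \lesssim \, (1+n)\|\xi\|_{\ell_2(\G)}\|\xi'\|_{\ell_2(\G)}.
\end{equation}

\demof{Theorem D} We may assume that $m$ is real. Let $g = x_0, x_1, \ldots, x_k = h$ be a geodesic in the Cayley graph and $i_0 = |g|-(g|h)$. Then
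$$|x_i| \, \ge \, \max\{|g|-i, \, |h|-k+i\} \, = \, (g|h) + |i-i_0|.$$
Adding the increments of $m$ gives $|m(g)-m(h)| \lesssim (1+(g|h))^{1-\gamma}$. In particular $m$ is bounded. Since $(g|gh) + (h^{-1}|h^{-1}g^{-1}) = |gh|$, the kernel
$$K(g,h) \, = \, \big( m(g)-m(gh) \big)\big( m(h^{-1})-m(h^{-1}g^{-1}) \big)$$
satisfies $|K(g,h)| \lesssim (1+|gh|)^{1-\gamma}$. For finitely supported Fourier series, set
$$B(f_1,f_2) \, = \, \sum\nolimits_{g,h}K(g,h)\widehat f_1(g)\widehat f_2(h)\lambda(gh).$$
We apply \eqref{RD} to $|\widehat f_1| * |\widehat f_2|$ and then Haagerup's inequality on each sphere. As $\gamma>4$
$$\|B(f_1,f_2)\|_\infty \, \lesssim \, \sum_{n \ge 0}(1+n)^{3-\gamma}\|f_1\|_2\|f_2\|_2 \, \lesssim \, \|f_1\|_2\|f_2\|_2.$$

Let $T = T_m$ and $T^\dag f = (Tf^*)^*$, which has symbol $m(g^{-1})$. Expanding $K$, we find
$$(Tf)(Tf)^* \, = \, T\big( f(Tf)^* \big) + T^\dag\big( (Tf)f^* \big) - TT^\dag(ff^*) + B(f,f^*).$$
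If $T$ has norm $N_p$ on $L_p(\Gh)$, then so does $T^\dag$, and
$$\|Tf\|_{2p}^2 \, \le \, 2N_p\|f\|_{2p}\|Tf\|_{2p} + (N_p^2+C)\|f\|_{2p}^2.$$
Thus $T$ is bounded for $p = 2,4,8,\ldots$ Interpolation and duality give all $1<p<\infty$.

We turn to the second assertion. If $m$ is as above and $x = \lambda(a)$, the commutator is compact already on $L_2(\Gh)$, because $m(ga)-m(g) \to 0$ as $|g| \to \infty$. For general $x$ we have
$$\|T_m(fx)-T_m(f)x\|_2 \, \lesssim \, \|f\|_\infty\|x\|_4,$$
and compactness follows by approximating $x$ in $L_4(\Gh)$ by finite sums. Finally, the topology of $\G \cup \partial\G$ is induced by a metric with $\rho(g,h) \le e^{-\epsilon(g|h)}$ for some $\epsilon>0$. The $\rho$-Lipschitz functions satisfy our decay hypothesis and are uniformly dense in $\mathcal C(\G \cup \partial\G)$. The commutator has norm at most $2\|m\|_\infty\|x\|_\infty$, so it is compact for every continuous $m$. \fin

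\subsection{Other groups and endpoints}

Theorems \ref{LP} and \ref{global} apply beyond hyperbolic groups. On any tree, the kernel $w^{d(x,y)}$ is a Schur multiplier of norm at most $|1-w^2|/(1-|w|^2)$, see \cite{HSS}. Hence $\ell$ has order $\alpha$ whenever the metric $\ell(g^{-1}h)$ embeds isometrically in the $\ell_1$-product of $\alpha$ trees. This covers the block length of a free product of groups and the word length of a finitely generated Coxeter group \cite{Ja}. In all these cases Theorem A holds, and so does Theorem B i) for $s>(2\alpha+1)/q$.

We have not treated the critical index $s = 3/q$ or weak type estimates at $p=1$. Our proof of Theorem C uses the gradient bound \eqref{grad}, so it does not cover arbitrary noncommutative Markov semigroups. Theorem D uses Haagerup's inequality with scalar coefficients, and we make no claim of complete boundedness there.

\end{document}
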